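\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{THM}{Theorem}
\newtheorem{CORO}[THM]{Corollary}
\newtheorem{PROB}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{DEF}{Definition}
\newtheorem*{REM}{Remark}
\numberwithin{equation}{section}

\def\k{{\bf k}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\M{\mathcal{M}}
\def\I{\mathcal{I}}
\def\v{\mathfrak{v}}
\def\m{\mathfrak{m}}
\def\reg{\mathrm{reg}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Proj}{Proj}
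\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Toric degenerations, Khovanskii bases and zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth polarized projective varieties $(Y,L)$ in characteristic zero degenerate to a (not necessarily normal) toric variety. Such a degeneration exists if and only if $c_1(L)^{\dim Y}$ is a multiple of the class of a single point in the rational Chow group. In particular, every rationally connected variety and every abelian variety has a toric degeneration for each polarization. The same method shows that the invariant ring of any representation of a finite or semisimple group degenerates to an affine semigroup algebra. The degenerations come from finite Khovanskii bases over valued extensions of the ground field. The criterion also decides when $Y$ has a tropicalization over Puiseux series with a prime cell of maximal dimension.
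\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A basic problem behind the theories of Newton-Okounkov bodies and Khovanskii bases is to decide which polarized projective varieties degenerate to toric varieties. This paper solves the problem for smooth varieties in characteristic zero. The answer depends on a single element of the Chow group of zero-cycles.

We first recall what is known. Let $\k$ be an algebraically closed field of characteristic $0$. Let $A$ be a finitely generated positively graded domain with $A_0=\k$, and let $Y=\Proj(A)$ have dimension $n\geq 1$. A homogeneous valuation of full rank with a finite Khovanskii basis degenerates $A$ to a semigroup algebra (\cite{An}). Kaveh and Manon showed that such valuations correspond to prime cones of maximal dimension in tropicalizations of $Y$, and they asked for embeddings that have such a cone (\cite[Theorem 2 and Problem 1]{KM}).

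Toric degenerations have been found for many special classes, such as Schubert and spherical varieties (\cite{Ca, AB}), and \cite[Proposition 14]{AKL} gives a sufficient condition. For arbitrary $Y$, Kaveh, Manon and Murata constructed a degeneration to a variety with an action of a torus of dimension $n-1$ (\cite{KMM}). The last dimension is a real difficulty. They showed that a smooth polarized curve has a toric degeneration exactly when a power of the polarization is a multiple of a point. Ilten and Wrobel gave singular rational curves whose coordinate rings have no homogeneous valuation of full rank with a finite Khovanskii basis (\cite{IW}).

We use the following notion, which is the polarized form of the one in \cite[Section 1]{Bo}.

\begin{DEF}[Toric degeneration]\label{def-degen}
A {\it toric degeneration} of $A$ is a finitely generated graded $\k[t]$-subalgebra $\A\subset A[t^{\pm1}]$, where $\deg t=0$, such that
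$$\A[t^{-1}]=A[t^{\pm1}]\quad\text{and}\quad \A/t\A\cong\k[S]$$
for a graded affine semigroup $S$. Its {\it center} is the center on $Y$ of the valuation of $\k(Y)$ given by the order of vanishing along $t=0$ in $\Proj(\A)$.
\end{DEF}

Thus $\Proj(\A)\to\mathbb{A}^1$ is a flat polarized family. It is trivial with fiber $Y$ away from $0$, and its special fiber is a reduced and irreducible toric variety. Fix $r_0$ such that $A_{r_0}$ generates the $r_0$-th Veronese subalgebra. Let $Y\subset\P$ be the resulting projective embedding, and put $L=\O_Y(1)$. Our main result is the following.

\begin{THM}\label{th-main}
Suppose that $Y$ is smooth. Then $A$ has a toric degeneration if and only if there is a point $p\in Y$ with
\begin{equation}\label{eq-chow}
c_1(L)^n=\deg(Y)\,[p]\quad\text{in }\ \CH_0(Y)\otimes\Q.
\end{equation}
More precisely, a point $p$ satisfies \eqref{eq-chow} if and only if it is the center of a toric degeneration of $A$.
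\end{THM}

For $n=1$ this is the criterion of \cite{KMM}. Necessity is a short specialization argument (Proposition \ref{prop-nec}), and the substance of the theorem is the converse. It has the following consequence (see Section \ref{sec-ex}).

\begin{CORO}\label{cor-rc}
Let $Y$ be a smooth projective variety that is rationally connected (for example, Fano) or abelian. Then the section ring of every ample line bundle on $Y$ has a toric degeneration.
\end{CORO}

The existence statement extends to normal varieties. Let $R(Y)$ be the group of zero-cycles generated by divisors of rational functions on complete curves contained in the smooth locus $Y_\reg$.

\begin{THM}\label{th-normal}
Suppose that $Y$ is normal. Let $p\in Y_\reg$, and let $H\subset Y_\reg$ be a zero-dimensional linear section. If a positive multiple of $H-\deg(Y)\,p$ lies in $R(Y)$, then $A$ has a toric degeneration with center $p$.
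\end{THM}

Rings of invariants are the classical examples of algebras without a finite SAGBI basis (\cite{Go}). For the alternating group on three letters, a toric degeneration was nevertheless found in \cite[Section 7]{KM}. Theorem \ref{th-normal} shows that this is a general phenomenon.

\begin{CORO}\label{cor-inv}
Let $G$ be a finite or semisimple group and $V$ a finite dimensional representation of $G$. Then $\k[V]^G$ has a toric degeneration.
\end{CORO}

Theorem \ref{th-main} also settles \cite[Problem 1]{KM} for smooth polarized varieties, provided that tropicalization is taken over the field $\k\{\!\{t\}\!\}$ of Puiseux series.

\begin{CORO}\label{cor-trop}
Suppose that $Y$ is smooth. Then \eqref{eq-chow} holds for some $p$ if and only if $A\otimes\k\{\!\{t\}\!\}$ has a graded presentation whose tropical variety contains a cell of maximal dimension with prime initial ideal.
\end{CORO}

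\begin{REM}
The special fibers that we construct are in general not normal. Also, Definition \ref{def-degen} does not require the family to be $\mathbb{G}_m$-equivariant. Equivariance is imposed in \cite{KMM}, and it amounts to asking for a finite Khovanskii basis over $\k$ itself. Our Khovanskii bases are defined over valued extensions of $\k$. Condition \eqref{eq-chow} is of course necessary for an equivariant degeneration, but we leave the following open.
\end{REM}

\begin{PROB}
Does \eqref{eq-chow} imply the existence of a $\mathbb{G}_m$-equivariant toric degeneration?
\end{PROB}

We now outline the proof of Theorem \ref{th-normal}. Suppose that a smooth complete intersection curve $C\subset Y$ carries a section $\sigma$ of a power of $L$ that vanishes only at $p$. Then the valuation attached to $C$ and $p$ has a finite Khovanskii basis (compare \cite{AKL, KMM}). A relation in the Chow group does not by itself provide such a curve. Over a valued field, however, it is enough that the zeros of $\sigma$ be infinitesimally close to $p$ in a suitable sense (Section \ref{sec-val}).

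We start with a rational section that vanishes only at $p$, and we remove its poles by changing the curve. Section \ref{sec-cycles} reduces to the case of a surface, and it writes the given rational equivalence as a chain of linear equivalences on smooth curves. Section \ref{sec-attach} shows how to attach such a curve to a high multiple of $C$ and smooth the union, so that the poles move along the attached curve. Poles that have been moved to a complete intersection can be removed if they are few compared with the zeros. The key step is Proposition \ref{prop-light}. It exchanges the poles for new ones that are arbitrarily few in this sense, while the degrees of all the curves involved stay bounded.

Several ingredients are borrowed. The reduction to a surface follows the pattern of \cite[Lecture 5]{Bl}, and it uses Hironaka's method of smoothing cycles by linkage (\cite{Hi}). Twisting by components of a special fiber comes from the theory of limit linear series (\cite{EH}). Matching sections by a choice of smoothing parameters is familiar from the plumbing of differentials (\cite{BCGGM}). Murthy's theorem that Chow classes detect complete intersection points on smooth affine varieties (\cite{Mu}) is an affine analogue of our result, although it is not used.

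\bigskip
\noindent{\bf Notation.}
\begin{itemize}
\item We assume, after regrading, that the degrees occurring in $A$ generate $\Z$.
\item A {\it form} is a homogeneous polynomial on $\P$. A {\it rational section} on a curve is a rational section of an integer power of $L$ that is nonzero on every component.
\item A {\it valued field} is an algebraically closed field $K\supset\k$ with a Krull valuation, of any rank, that is trivial on $\k$. We write $\O_K$, $\m_K$ and $\Gamma_K$ for its valuation ring, maximal ideal and value group. Products of ordered groups are ordered lexicographically.
\item $|Z|$ is the support of a cycle $Z$. On a curve, $\dv_x f$ is the Cartier divisor supported at $x$ with local equation $f$.
\item $h$ is a fixed linear form over $\k$ with $h(p)\neq0$.
\end{itemize}

\section{Toric degenerations and valuations on curves}\label{sec-val}
In this section we prove that \eqref{eq-chow} is necessary. We then reduce the construction of a toric degeneration to the construction of a curve with a suitable valuation.

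\subsection{The zero-cycle of a toric degeneration}
\begin{proposition}\label{prop-nec}
If $Y$ is smooth, then every point $p$ in the center of a toric degeneration $\A$ satisfies \eqref{eq-chow}.
\end{proposition}
\begin{proof}
After replacing $L$ by a power, we may assume that it extends to a line bundle $\mathcal{L}$ on $\mathcal{Y}=\Proj(\A)$. Let $\mathcal{W}\subset\mathcal{Y}\times Y$ be the closure of the graph of $\mathcal{Y}\setminus\mathcal{Y}_0\to Y$, and let $\pi$ and $\rho$ be its projections. The bundles $\pi^*\mathcal{L}$ and $\rho^*L$ differ by a Cartier divisor $V$ supported on the principal divisor $\mathcal{W}_0$. By \cite[Theorem 2.4]{Fu} we have $V\cdot[\mathcal{W}_0]=0$ in the Chow group of $\mathcal{W}_0$. Since $\rho_*[\mathcal{W}_0]=[Y]$, it follows that
$$c_1(L)^n=\rho_*\big(c_1(\pi^*\mathcal{L})^n\cap[\mathcal{W}_0]\big).$$

The fiber $\mathcal{Y}_0$ is integral, so $\pi$ is an isomorphism over its generic point. Hence exactly one component $E$ of $\mathcal{W}_0$ dominates $\mathcal{Y}_0$, and it has multiplicity one. The other components contribute zero by the projection formula. The variety $E$ is rational, so all its points are rationally equivalent. Finally, $\rho(E)$ is the center of $\A$.
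\end{proof}

\subsection{Anchored curves}
From now on $Y$ is normal and $p\in Y_\reg$. If $w$ is a valuation on the function field of a curve and $\psi$ is a rational section of $L^m$, we write $w(\psi)$ for $w(\psi/h^m)$. We put $w(0)=\infty$.

\begin{definition}\label{def-anchored}
Let $K$ be a nontrivially valued field with residue field $\k$. Let $C\subset (Y_\reg)_K$ be an integral curve that is cut out in $Y_K$, as a scheme, by $n-1$ forms. Let $\sigma$ be a rational section of $L^e$ on $C$, and let $w:K(C)^*\to\Gamma_K\times\Z$ be a surjective valuation that extends the valuation of $K$. Write $\nu$ for the last coordinate of $w$. We call $(C,\sigma,w)$ an {\it anchored curve} if the following hold.
\begin{itemize}
\item[(1)] We have $\dv\sigma=\Delta-Z$ as Cartier divisors. Here $\Delta$ is effective and nonzero, and its points specialize to $p$. The divisor $Z$ is effective, and its points are smooth points of $C$ that specialize into $Y_\reg\setminus\{p\}$.
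\item[(2)] Every form $f$ over $\O_K$ has $w(f)\geq0$, with equality exactly when the reduction of $f$ does not vanish at $p$.
\item[(3)] We have $\nu(\sigma)=\deg\Delta$, and $\nu(z)\neq0$ for some linear form $z$ over $\k$.
\end{itemize}
We call $Z$ the {\it poles} of the anchored curve and $\deg Z/\deg\Delta$ its {\it ratio}.
\end{definition}

The number $|\nu(z)|$ is the ramification index of $w$ over $K(z/h)$. Together with (1), this gives
\begin{equation}\label{eq-basic}
|\nu(z)|\leq\deg C,\qquad e\deg C=\deg\Delta-\deg Z.
\end{equation}

\begin{example}\label{ex-start}
Let $C\subset Y_\reg$ be a smooth curve through $p$, cut out by $n-1$ forms over $\k$. Let $\dv\sigma=Np-Z$, where $N>0$, $Z\geq0$ and $p\notin|Z|$. Over $K=\k\{\!\{t\}\!\}$ we get an anchored curve by taking for $w$ the order in $t$, followed by the order at $p$ of the leading coefficient.
\end{example}

\subsection{Khovanskii bases from anchored curves}
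\begin{proposition}\label{prop-kh}
If there is an anchored curve without poles, then $A$ has a toric degeneration with center $p$.
\end{proposition}
\begin{proof}
{\it Step 1: a valuation.} Let $x_1,\ldots,x_{n-1}$ cut out $C$. After raising $\sigma$ to a power, we may assume that it is the restriction of a form $x_n$. The functions $x_i/h^{\deg x_i}$, $i<n$, are regular parameters at the generic point of $C$. Taking successive orders of vanishing assigns to each $\psi\in K(Y)^*$ an exponent in $\Z^{n-1}$ and a leading coefficient in $K(C)^*$. Applying $w$ to this coefficient, we get a surjective valuation
$$\v:K(Y)^*\to\Z^{n-1}\times\Gamma_K\times\Z.$$
Its residue field is $\k$, by Abhyankar's inequality.

Fix a homogeneous fraction $\tau$ of degree $1$ of $A$. For $0\neq f\in A_m\otimes K$, put $\theta(f)=f/\tau^m\in K(Y)$. Let $\bar\v(f)\in\Z^{n+1}$ be obtained from $(m,\v(\theta(f)))$ by omitting the coordinate in $\Gamma_K$. The values of $\bar\v$ form a graded semigroup $S$ that generates $\Z^{n+1}$.

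{\it Step 2: finite generation.} The forms $h,x_1,\ldots,x_n$ have no common zero on $Y_K$. Hence $A_K$ is a finite module over $B=K[h,x_1,\ldots,x_n]$, and its rank is $r_0\deg\Delta$ by B\'ezout's theorem. The values of these forms span a sublattice of index $r_0\nu(\sigma)$, which is the same number. Choose homogeneous $f_i\in A_K$ whose values represent the cosets of this sublattice.

The products of the $f_i$ with the monomials of $B$ have distinct values. So the $f_i$ freely generate a $B$-module $F$ of full rank, and $\delta A_K\subset F$ for some nonzero homogeneous $\delta\in B$. Therefore $\k[S]$ is isomorphic to a submodule of a finite module over the polynomial ring $\k[\bar\v(B)]$. It follows that $S$ is finitely generated.

Suppose that a $K$-vector space has a finite basis with distinct values. Then the value of a linear combination is the value of one of its terms, and Gaussian elimination gives such a basis for every subspace. Applying this to $\delta(A_m\otimes K)\subset F$, we see that $S$ has exactly $\dim A_m$ elements of degree $m$.

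{\it Step 3: the family.} Choose homogeneous $b_1=h,b_2,\ldots,b_l\in A_K$ of positive degree whose values generate $S$. For each $a\in S$ choose a monomial $b^{\alpha(a)}$ of value $a$. By Step 2 these monomials form a basis of $A_K$.

Regard $\mathcal{K}=K(Y)$ as a field of scalars, valued by $\v$, and let $\m$ be the maximal ideal of its valuation ring. For homogeneous $f$ put $\tilde f=\theta(f)^{-1}f\in A\otimes_\k\mathcal{K}$. If $f=\sum c_ab^{\alpha(a)}$, then
$$\tilde f=\sum_a c_a\,\frac{\theta(b^{\alpha(a)})}{\theta(f)}\ \tilde b^{\alpha(a)}.$$
The nonzero coefficients in this sum have distinct values and add up to $1$. So the coefficient with $a=\bar\v(f)$ lies in $1+\m$, and the others lie in $\m$. This gives the following finitely many relations.
\begin{itemize}
\item[(a)] Each of a finite set of binomial generators of the toric ideal of $S$, evaluated at $\tilde b$, lies in $\m[\tilde b]$.
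\item[(b)] A finite set of generators of $A$ lies in $\mathcal{K}[\tilde b]$.
\item[(c)] We have $\tilde b_1=\lambda h$ with $\lambda\in\mathcal{K}$, and $\lambda z_i\in\m[\tilde b]$ for a basis $z_i$ of the linear forms that vanish at $p$.
\end{itemize}
In (c) we used Definition \ref{def-anchored}(2).

All the scalars that occur lie in $R[1/c]$, where $R$ is a finitely generated $\k$-subalgebra of the valuation ring and $0\neq c\in R$. Choose a formal arc in $\Spec(R)$ through the $\k$-point $\m\cap R$ along which $c$ is not identically zero. Along this arc the $\tilde b_i$ specialize to homogeneous elements of $A\otimes\k((t))$ that satisfy (a)--(c) with $\m=t\k[[t]]$.

Let $\hat\A$ be the $\k[[t]]$-algebra that they generate. By (b), $\hat\A_m$ is a lattice in $A_m\otimes\k((t))$. By (a), $\hat\A/t\hat\A$ is a quotient of $\k[S]$. The two algebras have the same Hilbert function, so they are equal.

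Put $\A=\hat\A\cap A[t^{\pm1}]$. Then $\A_m$ is a $\k[t]$-lattice in $A_m[t^{\pm1}]$ with completion $\hat\A_m$, so $\A/t\A=\k[S]$. The algebra $\A$ is generated by lifts of generators of $\k[S]$ together with generators of $A$ multiplied by a large power of $t$. Indeed, in each degree the quotient of $\A$ by the subalgebra so generated is divisible by $t$ and killed by a power of $t$. By (c), the center of $\A$ is $p$.
\end{proof}

\section{Rational equivalence on complete intersections}\label{sec-cycles}
In this section we put the rational equivalence of Theorem \ref{th-normal} into a convenient form.

The hypothesis of that theorem does not depend on $H$. Indeed, we can pass from $H$ to a general linear section by changing one equation at a time. Since $\Sing Y$ has codimension at least $2$, this can be done so that the other $n-1$ equations always cut out a curve in $Y_\reg$.

\subsection{Reduction to a surface}
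\begin{lemma}\label{lem-reduce}
Suppose that $n\geq3$ and that $(Y,p)$ satisfies the hypothesis of Theorem \ref{th-normal}. Then so does $(Y',p)$ for some normal hypersurface section $Y'$ with $Y'_\reg=Y'\cap Y_\reg$.
\end{lemma}
\begin{proof}
Take $H=Y\cap V(h_1,\ldots,h_n)$ general. A multiple of $H-\deg(Y)p$ equals $f_*\dv\varphi$, where $E$ is a smooth projective curve, possibly disconnected, $f:E\to Y_\reg$ is finite, and $\varphi$ is a rational function on $E$. Put $\Phi=|\dv\varphi|$. After a general change of the basis $h_i$, the curve $B=Y\cap V(h_1,\ldots,h_{n-1})$ is smooth, lies in $Y_\reg$, is not contained in $f(E)$, and meets $f(\Phi)$ only in $H$.

We first move the relation to a curve with planar singularities. Let $\delta\subset Y\times E$ be the graph of $f$. Let $a=(a_1,\ldots,a_n)$ be general sections of a sufficiently ample line bundle that vanish on $\delta$. Then $V(a)=\delta\cup G$ for a smooth curve $G$. Let $G'=V(a+b)$, where the sections $b_i$ vanish on $Y\times\Phi$. The curves $\delta\cup G$ and $G'$ have the same reduced fibers over $\Phi$. Hence, with $\mathrm{pr}$ the projection to $Y$,
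$$f_*\dv\varphi=\mathrm{pr}_*\dv(\varphi|_{G'})-\mathrm{pr}_*\dv(\varphi|_{G}).$$

For $y\in\Phi$, we can prescribe any finite jet of the map $G'\to Y$ at $(f(y),y)$ by prescribing a jet of $b$. For each $x\in f(\Phi)$ fix a smooth surface germ at $x$, which contains $B$ if $x\in B$. We require the corresponding branches of $\mathrm{pr}(G')$ to lie in this germ to high order, with tangents different from one another and from that of $B$. The union of these branches and $B$ then has embedding dimension at most $2$. Indeed, it projects onto an ordinary plane singularity, and the equations of the germ restrict to elements of the conductor of that singularity.

Choose $b$ general subject to these conditions. A point of $Y\times E$ outside $\delta$ imposes $n$ conditions on $G$ and on $G'$. Pairs of points with the same image in $Y$ form a family of dimension $n+2<2n$, and tangent directions contracted by $\mathrm{pr}$ form a family of dimension $n+1$. At the finitely many points of $G\cap\delta$, the tangent of $G$ varies in a pencil with the second order jet of $a$. A dimension count therefore shows that $G'$ is smooth and that $\mathrm{pr}$ immerses $G\sqcup G'$ in $Y_\reg$. It also shows that the image $\Omega$ meets $B$ only in $H$ and has only the prescribed branches at $f(\Phi)$. The other singular points of $\Omega$ come from the common points of $G$ and $G'$ over $\Phi$, and they have two smooth branches. Thus $\Omega\cup B$ has embedding dimension at most $2$ everywhere.

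For large $m$, let $F$ be a general form of degree $m$ that restricts to $0$ on $\Omega$ and to $h_n^m$ on $B$. Put $Y'=Y\cap V(F)$. A singularity of $Y'$ at a point where $\Omega\cup B$ has embedding dimension $i$ imposes $n-i$ conditions on $F$. So, as in \cite{KA}, $Y'$ is smooth along $\Omega\cup B$. By Bertini's theorem it is normal, and smooth along $Y_\reg$. The cycle $mH=B\cdot Y'$ is a linear section of $Y'$, and our relation is supported on $\Omega\subset Y'_\reg$.
\end{proof}

If $n\geq2$, repeated use of the lemma gives a normal surface $X\subset Y$, cut out by $n-2$ forms, such that $(X,p)$ satisfies the hypothesis of Theorem \ref{th-normal}. From now on zero loci of forms are taken in $X$.

\subsection{Divisors on good curves}
Let $\Sigma\subset X(\k)$ be a finite set that contains $\Sing X$. Unless stated otherwise, $\Sigma=\Sing X\cup\{p\}$.

A nonzero form over a valued field $K$ can be scaled to have coefficients in $\O_K$ and nonzero reduction. We call the form {\it admissible} if this reduction vanishes at no point of $\Sigma$. A point lies on an admissible linear form if and only if it does not specialize into $\Sigma$. If $a$ is admissible and $f$ is any form of the same degree, then $f+\lambda a$ is admissible for infinitely many $\lambda\in K$. So admissible forms are Zariski dense in every affine space of forms that is stable under adding multiples of $a$. We use this fact whenever we apply Bertini's theorem.

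A {\it good curve} is a smooth curve $V(d)\subset X_K$ with $d$ admissible. It is ample, and hence irreducible. Let $P$ be the group of zero-cycles generated by the divisors of rational sections on good curves.

\begin{lemma}\label{lem-unit}
Let $\Omega=V(a)\subset (X_\reg)_K$ be a reduced curve, and let $\chi$ be a rational section on $\Omega$ that is a unit at the singular points. Suppose that $a$ is admissible, or else that $K=\k$ and $\chi$ is a unit along $\Sigma\cap\Omega$. Then $\dv\chi\in P$.
\end{lemma}
\begin{proof}
Write $\chi=G/G'$, where $G$ and $G'$ are forms of large degree that do not vanish at the singular points of $\Omega$ or along $\Sigma\cap\Omega$. After adding general multiples of $a$, we may assume that $V(G)$ and $V(G')$ are good curves. Then $\dv\chi=\dv(a|_{V(G)})-\dv(a|_{V(G')})$.
\end{proof}

\begin{lemma}\label{lem-P}
If $a$ is admissible and $\Omega=V(a)$ is reduced, then the cycle of every rational section on $\Omega$ lies in $P$.
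\end{lemma}
\begin{proof}
We use induction on the largest multiplicity of a point of $\Omega$, the smooth case being trivial. It is enough to treat a form $b$.

Let $x$ be a point of multiplicity $\mu\geq2$, and let $V(\xi_x)$ be a general good curve through $x$. By Weierstrass division, $b\equiv\xi_x^{i_x}c$ modulo $a$ in $\hat\O_{X,x}$, where $c$ has order less than $\mu$. Let $c_x$ be a general admissible form of large degree that agrees with $c$ to high order at $x$. Then $V(c_x)$ is smooth away from $x$ and has multiplicity less than $\mu$ at $x$.

The section $b/\prod_x\xi_x^{i_x}c_x$ is a unit at all singular points of $\Omega$, so its divisor lies in $P$ by Lemma \ref{lem-unit}. The cycles of $\xi_x$ and $c_x$ on $\Omega$ are the cycles of $a$ on $V(\xi_x)$ and $V(c_x)$. These lie in $P$ by induction.
\end{proof}

\begin{lemma}\label{lem-avoid}
Let $K=\k$, and let $H$ be a general zero-dimensional linear section of $X$. Every cycle $Z\in R(X)+\Z H$ with $p\notin|Z|$ lies in $P$.
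\end{lemma}
\begin{proof}
Let $P_0$ be defined like $P$, but with $\Sigma=\Sing X$. An irreducible complete curve in $X_\reg$ is a component of a reduced curve $V(a)\subset X_\reg$. A function on it extends by $1$ to the other components. So $Z\in P_0$ by Lemma \ref{lem-P}.

Let $V(a)\subset X_\reg$ be a smooth curve through $p$, and let $b$ be a form that restricts to a uniformizer at $p$. Let $\epsilon$ be the class of the cycle $[V(a,b)]$ modulo $P$. By Lemma \ref{lem-unit}, every rational section $\varphi$ on $V(a)$ satisfies $\dv\varphi\equiv\ord_p(\varphi)\,\epsilon$. In particular, $\epsilon$ does not depend on $b$. Taking $b$ general and exchanging the roles of $a$ and $b$, we see that it does not depend on $a$ either. So each cycle in $P_0$ is congruent to $\epsilon$ times its multiplicity at $p$.
\end{proof}

\subsection{Chains}
\begin{definition}
A {\it chain} consists of effective zero-cycles $Z_0,\ldots,Z_l$ on $X_K$, whose points do not specialize into $\Sigma$, and good curves $D_0,\ldots,D_l$, where $l\geq1$, such that:
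\begin{itemize}
\item[(1)] for $i<l$, the cycle $Z_i-Z_{i+1}$ is a principal divisor on $D_i$, and $D_i\cap|Z_i|\cap|Z_{i+1}|=\emptyset$;
\item[(2)] $Z_l$ is the divisor of a section of a power of $L$ on $D_l$.
\end{itemize}
The {\it size} of the chain is the maximum of $l$, $\deg Z_0$ and the degrees of the $D_i$. The chain is {\it adapted} to a cycle $Z$ and a curve $C$ if $Z_0$ is proportional to $Z$ and $|Z_1|\cap C=\emptyset$.
\end{definition}

\begin{lemma}\label{lem-chain}
Let $Z\neq0$ be an effective cycle with a positive multiple in $P$, and let $C$ be any curve. Then there is a chain adapted to $Z$ and $C$.
\end{lemma}
\begin{proof}
We may assume that $Z=\sum_i\dv\varphi_i$, where $\varphi_i$ is a rational section of $L^{f_i}$ on a good curve $G_i$. Choose a good curve $\Theta=V(\theta)$, different from $C$ and from the $G_i$, that contains the supports of all these divisors. Put $m=\deg\theta$. On $G_i$ write
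$$\dv(\varphi_i^m/\theta^{f_i})=B_i^+-B_i^-,$$
where $B_i^+$ and $B_i^-$ are effective and have disjoint supports. They are supported on $\Theta$, and $mZ-\sum(B_i^+-B_i^-)$ is the divisor of a rational section on $\Theta$.

Let $E$ be an effective divisor of large degree on $\Theta$. We can make three moves
$$E\ \longrightarrow\ E'\ \longrightarrow\ B_i^++E''\ \longrightarrow\ B_i^-+E''.$$
The first two are linear equivalences on $\Theta$, with $E'$ and $E''$ general in their base point free linear systems. The third is a linear equivalence on $G_i$. Each move satisfies (1), and $|E'|\cap C=\emptyset$. Start from $E=NmZ$ with $N$ large, and make these moves $N$ times for every $i$. The resulting divisor satisfies (2) on $\Theta$.
\end{proof}

\begin{lemma}\label{lem-bound}
Let $Z=[V(F,s)]-c\,[V(d,s)]$ be a nonzero effective zero-cycle on $X_K$, where $F$ and $d$ are admissible forms with reduced zero loci. Then there is a chain adapted to $Z$ and $V(s)$ whose size is bounded in terms of $c$ and the degrees of $F$, $d$ and $s$, independently of $K$.
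\end{lemma}
\begin{proof}
By Lemmas \ref{lem-P} and \ref{lem-chain}, an adapted chain exists over every valued field. Fix $c$ and the degrees. The hypotheses are first order conditions on the coefficients of $F$, $d$ and $s$, in the language of valued fields with constants in $\k$. So is the existence of an adapted chain of at most a given size. If there were no bound, an ultraproduct of a sequence of counterexamples would have no adapted chain at all.
\end{proof}

\section{Attaching a good curve}\label{sec-attach}
In this section we describe the operation by which anchored curves are modified.

Fix an anchored curve $(C,\sigma,w)$ over $K$ with $C=V(s)\subset X_K$, and a good curve $D=V(d)$ of genus $g_D$. Put $m=\deg s$ and $m'=\deg d$. The curve $D$ is disjoint from $\Delta$, so the set $T=C\cap D$ is finite and nonempty. Also $\nu(d)=0$, by Definition \ref{def-anchored}(2). Let $Z^\circ$ be the part of $Z$ outside $D$. We assume that the numbers
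$$\mu_x=\mathrm{mult}_x(Z)/(C\cdot D)_x,\qquad x\in T,$$
are integers, as they are after raising $\sigma$ to a power. Then $\sigma d^{\mu_x}$ is a unit on $C$ at $x$.

We will attach $D$ with multiplicity $j\geq1$. If $j=1$, put $\tilde X=X_K$. If $j>1$, let $\tilde X$ be the blowup of $X_K$ at a set $Q\subset D\setminus C$ of $(D^2)$ distinct points. We keep the notation $D$ for the strict transform and $d$ for its equation. In both cases $\O_{\tilde X}(-iD)$ has degree $0$ on $D$ for $0\leq i<j$. Hence every line bundle $\mathcal{P}$ on the scheme $jD$ satisfies
\begin{equation}\label{eq-van}
H^1(jD,\mathcal{P})=0\quad\text{if }\ \deg\mathcal{P}|_D>2g_D-2.
\end{equation}
The purpose of the blowup is to make this bound independent of $j$.

Let $q$ be a prime and $r$ a positive integer. Put
$$u=s^q,\qquad v=d^j,\qquad r_x=r+\mu_x,\qquad e'=j(e-rm').$$
Let $y_1,\ldots,y_b$ be points of $D$, not necessarily distinct, outside $C$ and the exceptional curves. Let $\zeta_i\in\O_{\tilde X,y_i}$ restrict to a uniformizer on $D$, and let $n_i\in\Z$.

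\begin{proposition}\label{prop-attach}
Suppose that $q$ exceeds a bound that depends only on $m$, $m'$, $b$ and the number of points of $|Z|$. Suppose also that $L^{e'}$ has a rational section $\psi$ on $jD$ with
\begin{equation}\label{eq-hyp}
\dv\psi=\sum_{x\in T}r_x\dv_xu+\sum_in_i\dv_{y_i}\zeta_i.
\end{equation}
Give $K'=K\{\!\{t\}\!\}$ the composite valuation, with value group $\Q\times\Gamma_K$. Then there is an integral curve $V(s')\subset(X_\reg)_{K'}$ with $\deg s'=qm+jm'$ whose strict transform $C'$ in $\tilde X_{K'}$ has the following properties.
\begin{itemize}
\item[(1)] $C'$ contains $|Z^\circ|$ in its smooth locus. It contains each $y_i$, the divisor $\dv_{y_i}\zeta_i$ on $C'$ has degree $j$, and $\zeta_i$ divides $d^j$ in $\O_{C',y_i}$.
\item[(2)] For some $N>0$ there is a rational section $\sigma'$ on $C'$ with
$$\dv\sigma'=\Delta'-Njq\,Z^\circ+N\sum_in_i\dv_{y_i}\zeta_i,$$
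where $\Delta'$ is effective of degree $Njq\deg\Delta$ and its points specialize to $p$.
\item[(3)] There is a valuation $w'$ on $K'(C')$ that satisfies all the requirements of Definition \ref{def-anchored} with respect to $\sigma'$ and $\Delta'$.
\end{itemize}
If $j=1$, then $C'$ can be made to avoid any given finite set of $K$-points disjoint from $|Z^\circ|$ and the $y_i$.
\end{proposition}
\begin{proof}
We take $q$ so large that $q>\deg C$ and $q-1-b>2g_D-2$. We also require that $qm$ exceed $b$ plus twice the number of points of $|Z|$, that $H^1(X,L^{qm})=0$, and that all sections of $L^i$ on $X$ with $i\geq qm$ come from forms. We trivialize line bundles locally without further mention.

Let $\kappa$ be a common multiple of the $r_x$. Put $\ell_x=\kappa/r_x$ and $\ell=\min\ell_x$, and let $W\subset T$ be the set where this minimum is attained. Near $x\in T$ write
$$\sigma^jv^{-r}=\alpha_xv^{-r_x}\ \text{ on }C,\qquad\psi=\beta_xu^{r_x}\ \text{ on }jD,$$
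where $\alpha_x$ and $\beta_x$ are units. Choose a unit $\gamma_x\in\O_{\tilde X,x}$ with
\begin{equation}\label{eq-glue}
\gamma_x^{r_x}\equiv\alpha_x/\beta_x\pmod{(s,v)}.
\end{equation}
This is possible because $\O_{\tilde X,x}/(s,v)$ is an Artinian local ring over an algebraically closed field of characteristic $0$.

\smallskip
{\it Step 1: the equation.} Let $\mathcal{H}=L^{qm}\otimes\O_{\tilde X}(jD)$. We construct a polynomial $g=\sum_{\lambda\geq\ell}t^\lambda g_\lambda$, with $g_\lambda\in H^0(\tilde X,\mathcal{H})$, that has the following properties.
\begin{itemize}
\item[(a)] At each $x\in T$ we have $uv-g=u_xv_x-t^{\ell_x}\tilde\gamma_x$ in $\O_{\tilde X,x}[t]$. Here $u_x\equiv u$ and $v_x\equiv v$ modulo $t^\ell$, and $\tilde\gamma_x\equiv\gamma_x$ modulo $(t,s,v)$.
\item[(b)] At $y_i$, every $g_\lambda$ lies in the ideal $(\zeta_i,v)$.
\item[(c)] Every $g_\lambda$ vanishes on $|Z^\circ|$, and $g_\ell|_C$ has simple zeros there.
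\item[(d)] $\nu(g_\ell/v)$ is prime to $q$.
\end{itemize}

Start with $u_x=u$ and $v_x=v$. Suppose that the $g_i$ with $i<\lambda$ have been chosen so that, for all $x$ with $\ell_x\geq\lambda$,
$$uv-\sum_{i<\lambda}t^ig_i\equiv u_xv_x+t^\lambda\rho_x\pmod{t^{\lambda+1}}$$
with $\rho_x\in\O_{\tilde X,x}$. We require (b), together with
$$g_\lambda\equiv\rho_x\bmod(u,v)\ \text{ if }\ell_x>\lambda,\qquad g_\lambda\equiv\rho_x+\gamma_x\bmod(s,v)\ \text{ if }\ell_x=\lambda.$$
These conditions can be met by prescribing the restriction of $g_\lambda$ to the Cartier divisor
$$E_\lambda=\sum_{\ell_x>\lambda}\dv_xu+\sum_{\ell_x=\lambda}\dv_xs+\sum_i\dv_{y_i}\zeta_i$$
on $jD$. The points of $W$ never occur in the first sum, so $\mathcal{H}(-E_\lambda)$ has degree at least $q-1-b$ on $D$. By \eqref{eq-van}, the required section exists on $jD$. It extends to $\tilde X$ because $H^1(\tilde X,L^{qm})=0$.

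Adding an element of $vH^0(L^{qm})$, we achieve (c). For $\lambda=\ell$ we also add $c\,vza$. Here $z$ is as in Definition \ref{def-anchored}, $a$ is an admissible form of degree $qm-1$ that vanishes twice along $|Z^\circ|$, and $c\in K$ has very negative valuation. Then $\nu(g_\ell/v)=\nu(z)$, and (d) follows from \eqref{eq-basic}.

Now, for each $x$ with $\ell_x>\lambda$, write $\rho_x-g_\lambda=a'u+a''v$. Replace $u_x$ by $u_x+t^\lambda a''$ and $v_x$ by $v_x+t^\lambda a'$. This restores the inductive hypothesis for $\lambda+1$. We stop at $\lambda=\max\ell_x$, and then (a) holds.

For the last assertion of the proposition, add one more term of higher order in $t$. Its coefficient is a form that vanishes at the $y_i$ and on $|Z^\circ|$, but at none of the given points.

\smallskip
{\it Step 2: the curve and its valuation.} Let $\C\subset\tilde X\times\Spec K[[t]]$ be defined by $uv=g$. It is flat and Cohen-Macaulay, with special fiber $qC+jD$. Let $C'$ be its fiber over $K'$, and let $s'$ be a form that corresponds to $uv-g$.

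By (b), near $y_i$ the function $\zeta_i$ divides $v$ on $\C$, and it cuts out the constant family $V(\zeta_i,v)$ of length $j$. By (c), near $x\in|Z^\circ|$ the function $g/t^\ell$ cuts out on $\C$ a family of length $q$ supported on the constant section $x$. Moreover, $C'$ is smooth at $x$ because $q\geq2$. This proves (1).

Let $\pi=t^{1/i}$, where $q$ divides $i$. Let $O$ be the local ring of $\tilde X\times\Spec K[[\pi]]$ at the generic point of $C$ in the special fiber. The ring
$$B=O[\xi]\big/\big(s-t^{\ell/q}\xi,\ \ \xi^q-g/(t^\ell v)\big)$$
is finite over $O$, has positive dimension, and becomes $O[1/\pi]/(uv-g)$ after inverting $\pi$. By (d),
$$B/\pi B=K(C)[\xi]/(\xi^q-g_\ell/v)$$
is a field $K^\sharp$. So $B$ is a discrete valuation ring. Hence exactly one component of $C'$ has $C$ in its closure, and this component is reduced.

No component of $C'$ can specialize to $D$ alone. Indeed, on its closure the function $u_x$ would have an isolated zero at $x\in T$, by (a), and this contradicts the principal ideal theorem. So $C'$ is integral, and so is its image $V(s')$.

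By (d) again, $w$ extends to $K^\sharp$ with value group $\Gamma_K\times\frac1q\Z$. The rings $B$, for varying $i$, define a $\Q$-valued valuation of $K'(C')$ with residue field $K^\sharp$. Compose it with the extension of $w$, and multiply the last coordinate by $q$. This gives a surjective valuation $w'$ with values in $\Gamma_{K'}\times\Z$. It inherits condition (2) of Definition \ref{def-anchored} from $w$. Suppose that a rational section $\chi$ reduces, after multiplication by a power of $t$, to a rational section $\bar\chi$ on $C$. Then
\begin{equation}\label{eq-nu}
\nu'(\chi)=q\,\nu(\bar\chi).
\end{equation}
In particular, $\nu'(z)\neq0$.

\smallskip
{\it Step 3: a line bundle.} By (a), near $x\in T$ we have $t^\kappa=u_x^{r_x}v_x^{r_x}\tilde\gamma_x^{-r_x}$ on $\C$. So there is a Cartier divisor $V$ on $\C$ with equation $1$ outside $C$, equation $t^\kappa$ outside $D$, and equation $u_x^{r_x}$ at $x\in T$. Let $\mathcal{E}_i$ and $\mathcal{E}_x$ be the Cartier divisors of Step 2, which are supported on the constant sections $y_i$ and $x\in|Z^\circ|$. Put
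$$\M=L^{e'}\Big(-V-\sum_in_i\mathcal{E}_i+j\sum_{x\in|Z^\circ|}\mathrm{mult}_x(Z)\,\mathcal{E}_x\Big).$$

On the reduced curve $C=V(t,s)$, the expression $t^\kappa\sigma^jv^{-r}$ is a section of $\M$ with divisor $j\Delta$. In particular, $\M$ is ample on $C$. The subscheme $V(t^\ell,v)\subset\C$ is the constant family $jD\times\Spec K[t]/(t^\ell)$. By \eqref{eq-hyp}, $\psi$ is a nowhere vanishing section of $\M$ on it.

In terms of the generator $u_x^{r_x}$ of $\M$ at $x\in T$, these two sections are $\alpha_x\gamma_x^{-r_x}$ and $\beta_x$ on the intersection $V(t,s,v)$. They agree there by \eqref{eq-glue}. So they define a section $\tau$ of $\M$ on the subscheme of $\C$ with ideal
$$\I=(t,s)\cap(t^\ell,v).$$

\smallskip
{\it Step 4: lifting the section.} We claim that $H^1(\C,\I\otimes\M^N)=0$ for large $N$. By Nakayama's lemma, it is enough to prove this with $\I/t\I$ in place of $\I$.

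At the generic point of $D$ the ideal $\I$ is generated by $t^\ell$. So division by $t^\ell$ maps $\I/t\I$ onto a fractional ideal $\mathcal{F}$ on $jD$, with kernel supported on $C$. Since $\M$ is ample on $C$, the kernel has no $H^1$ after twisting by a large power of $\M$.

The ideal $\I$ contains $t^\ell$ and $sv$. Their images in $\mathcal{F}$ are $1$ and $g_\ell/s^{q-1}$, and $g_\ell$ is a unit at the points of $W$. So $\mathcal{F}$ contains the line bundle $\O_{jD}\big((q-1)\sum_{x\in W}\dv_xs\big)$, with a quotient of finite length. By \eqref{eq-van}, $H^1(\mathcal{F})=0$. As $\M$ is trivial on $jD$, the claim follows.

Thus $\tau^N$ lifts to a section of $\M^N$ on $\C$. Its zero locus meets the special fiber only in $|\Delta|$. So it restricts on $C'$ to an effective Cartier divisor $\Delta'$ whose points specialize to $p$, and
$$\deg\Delta'=q\deg\M^N|_C=Njq\deg\Delta.$$
Regarded as a rational section $\sigma'$ of $L^{Ne'}$, the lift satisfies (2). By \eqref{eq-nu} we have $\nu'(\sigma')=Nq\,\nu(\sigma^jv^{-r})=\deg\Delta'$, which completes the proof of (3).
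\end{proof}

\section{Removing the poles}\label{sec-poles}
In this section we apply Proposition \ref{prop-attach}, first with $j=1$ and then with $j$ large, and we prove the theorems. We keep the notation of Section \ref{sec-attach}.

\subsection{Moving the poles along a chain}
\begin{lemma}\label{lem-move}
Let $\varphi$ be a rational section of $L^f$ on a good curve $D$, with $\dv\varphi=Z-Z'$. Suppose that $Z'$ is effective and has no point in $C\cap D$. Let $q$ be as in Proposition \ref{prop-attach}, with $b$ the number of points of $|Z'|\cap D$, and suppose that $e>qf$. Then there is an anchored curve $V(s')$, with $\deg s'=qm+m'$, that has poles $cZ'$ and $\deg\Delta'=c\deg\Delta$ for some $c>0$. It can be made to avoid any given finite set of $K$-points outside $|Z'|$.
\end{lemma}
\begin{proof}
Raise $\sigma$ and $\varphi$ to a common power, so that the $\mu_x$ and $r=(e-qf)/(qm+m')$ become integers. Take $j=1$. Then $e'=qf+rqm$, and $\psi=\varphi^qu^r$ has divisor $\sum r_x\dv_xu-q(Z'-Z^\circ)$. Now apply Proposition \ref{prop-attach}. The new curve is smooth at each $y_i$, because $\dv_{y_i}\zeta_i$ has degree one.
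\end{proof}

\begin{corollary}\label{cor-move}
Suppose that $(C,\sigma,w)$ has ratio less than $1$, and that a chain adapted to $Z$ and $C$ is given.
\begin{itemize}
\item[(1)] There is an anchored curve with the same ratio whose poles are the divisor of a section of a power of $L$ on a good curve.
\item[(2)] If the ratio is less than a positive constant that depends only on $m$ and the size of the chain, then there is an anchored curve without poles.
\end{itemize}
\end{corollary}
\begin{proof}
By \eqref{eq-basic}, a ratio less than $1$ means that $e>0$. Suppose that the poles are a multiple of $Z_i$, where $i<l$, and that the curve avoids $|Z_{i+1}|\setminus|Z_i|$. This holds for $i=0$ after raising $\sigma$ to a power. Then $Z_{i+1}$ has no point in $C\cap D_i$, so Lemma \ref{lem-move} applies with $f=0$. It preserves the ratio, and it lets us avoid the points needed for the next step. After $l$ steps we obtain (1).

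Each prime $q$ can be chosen in terms of the current value of $m$ and the size of the chain. So, by induction, the degree of the final curve $C$ is bounded in terms of the original $m$ and this size. The same is true of the prime $q$ needed for one more step along $D_l$. The poles are now the divisor of a section of some $L^f$ on $D_l$, and by \eqref{eq-basic}
$$\frac ef=\frac{\deg D_l}{\deg C}\Big(\frac{\deg\Delta}{\deg Z}-1\Big).$$
This exceeds $q$ if the ratio is small enough. Lemma \ref{lem-move} with $Z'=0$ then gives (2).
\end{proof}

\subsection{Making the ratio small}
We first show that a line bundle on $jD$ that is trivial on $D$ can be represented by a divisor with a bounded number of terms, all with coefficient $\pm1$. Fix distinct points $y_1,\ldots,y_{2g_D}$ of $D$ outside $C$ and the exceptional curves. Fix functions $\zeta_i\in\O_{\tilde X,y_i}$ that restrict to uniformizers on $D$.

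\begin{lemma}\label{lem-unip}
Let $\mathcal{P}$ be a line bundle on $jD$ that is trivial on $D$. Then there are $\zeta_i'\equiv\zeta_i\pmod d$ such that $\mathcal{P}\cong\O_{jD}\big(\sum_i\dv_{y_i}\zeta_i'-\sum_i\dv_{y_i}\zeta_i\big)$.
\end{lemma}
\begin{proof}
Suppose that the two bundles are isomorphic on $aD$, where $1\leq a<j$. On $(a+1)D$ they then differ by the image of a class in $H^1(D,\O_D(-aD))$. Replacing $\zeta_i'$ by $\zeta'_i+c_id^a$ changes this class by the coboundary of the principal parts $c_id^a/\zeta_i$. Every class arises in this way, because $\O_D(-aD+\sum y_i)$ has degree $2g_D$ and so has no $H^1$.
\end{proof}

\begin{proposition}\label{prop-light}
Suppose that $(C,\sigma,w)$ has ratio less than $1$, and that $Z=\dv\varphi$ for a section $\varphi$ of $L^f$ on a good curve $D$. Then there is a sequence of anchored curves of bounded degree, whose ratios tend to $0$, and which have adapted chains of bounded size.
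\end{proposition}
\begin{proof}
Choose $q$ as in Proposition \ref{prop-attach} for $b=4g_D$. This choice does not depend on $j$. Since $e>0$, we can then choose $j>1$ with $je>qf$. Both $q$ and $j$ stay fixed from now on.

Replace $\sigma$ and $\varphi$ by their $M$-th powers, where $M$ is large and so divisible that the $\mu_x$ and
$$r=(je-qf)/(qm+jm')$$
are integers. Below, {\it bounded} means bounded independently of $M$. Note that $\deg\Delta\geq M$.

We have $e'=qf+rqm$. The section $\varphi^qu^r$ shows that the line bundle $L^{e'}(-\sum r_x\dv_xu)$ on $jD$ is trivial on $D$. By Lemma \ref{lem-unip}, hypothesis \eqref{eq-hyp} holds with $4g_D$ terms, all with $n_i=\pm1$. Proposition \ref{prop-attach} now gives an integral curve $\Omega=V(s')$ of bounded degree, a valuation $w'$, and a rational section $\sigma'$. On the strict transform $C'$ we have
$$\dv\sigma'=\Delta'+N\sum_i\dv_{y_i}(\zeta_i'/\zeta_i),\qquad\deg\Delta'\geq NM.$$
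It remains to correct $\sigma'$ on $\Omega$ at the points $y_i$ and at the points of $Q$.

For $x=y_i$ put $\rho_x=\zeta_i'/\zeta_i$. For $x\in Q$, the section $\sigma'$ is a unit in the normalization of $\O_{\Omega,x}$. Choose a unit $\rho_x$ of this normalization such that $\rho_x^N$ agrees with $\sigma'$ to high order. In both cases $\sigma'/\rho_x^N$ is a unit of $\O_{\Omega,x}$, and $\dv_x\rho_x$ has degree $0$.

Put $c=\max(j,2p_a(\Omega))$. Then $d^c\rho_x^{\pm1}\in\O_{\Omega,x}$. At $y_i$ this follows from Proposition \ref{prop-attach}(1). At $x\in Q$ it holds because $d$ vanishes at $x$ and the conductor has colength at most $2p_a(\Omega)$ in the normalization. So
$$E=\dv(d^c)+\sum_x\dv_x\rho_x$$
is an effective Cartier divisor on $\Omega$ with $E\leq\dv(d^{2c})$. Its associated cycle is $c\,[V(d,s')]$, and its degree is bounded.

Choose a large but bounded $c'>2c$ such that $c'm'>\deg s'$ and $L^{c'm'}(-E)$ is generated on $\Omega$ by forms. The space of forms of degree $c'm'$ that vanish on $E$ contains the admissible form $d^{c'}$ and all multiples of $s'$. Let $F$ be a general admissible member. By Bertini's theorem $V(F)$ is reduced, and $\dv(F|_\Omega)=E+Z'$ with $Z'$ effective, nonzero, and supported at smooth points of $\Omega$.

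The section $\sigma''=\sigma'\,(d^c/F)^N$ has divisor $\Delta'-NZ'$ on $\Omega$. Since $d$ and $F$ are admissible, $\nu'(\sigma'')=\nu'(\sigma')$, and no point of $Z'$ specializes into $\Sigma$. Thus $(\Omega,\sigma'',w')$ is an anchored curve. The degree of $Z'$ is bounded, and the ratio is at most $\deg Z'/M$. Finally,
$$Z'=[V(F,s')]-c\,[V(d,s')],$$
so Lemma \ref{lem-bound} provides an adapted chain of bounded size.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{th-normal}]
By Proposition \ref{prop-kh}, it is enough to find an anchored curve without poles. If $n=1$, this is given by Example \ref{ex-start}.

Let $n\geq2$, and let $X$ be the surface obtained from Lemma \ref{lem-reduce}. Take a smooth hyperplane section $C\subset X_\reg$ through $p$. For large $N$ there is a rational section $\sigma$ of $L$ on $C$ with divisor $Np-Z$, where $Z$ is effective and nonzero and $p\notin|Z|$. Example \ref{ex-start} gives an anchored curve with ratio less than $1$.

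By hypothesis, a positive multiple of $Z$ lies in $R(X)+\Z H$. Lemmas \ref{lem-avoid} and \ref{lem-chain} give a chain adapted to $Z$ and $C$. By Corollary \ref{cor-move}(1), we obtain an anchored curve to which Proposition \ref{prop-light} applies. A sufficiently late term of the resulting sequence satisfies the hypothesis of Corollary \ref{cor-move}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
If $Y$ is smooth, $R(Y)$ is the group of cycles rationally equivalent to zero. So the theorem follows from Proposition \ref{prop-nec} and Theorem \ref{th-normal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-trop}]
We use the Gr\"obner polyhedral structure on tropical varieties over a valued field (\cite[Chapters 2 and 3]{MS}). Given a toric degeneration $\A$, present $A\otimes\k\{\!\{t\}\!\}$ by homogeneous lifts to $\A$ of monomial generators of $\k[S]$. The initial ideal at the weight $0$ is the toric ideal of $S$. It is prime, contains no monomials, and has a lineality space of dimension $n+1$. So $0$ lies in the relative interior of a prime cell of maximal dimension.

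Conversely, take a rational point in the relative interior of such a cell. After rescaling the generators by powers of $t$, and renaming a root of $t$ as $t$, we may assume that this point is $0$ and that the generators lie in $A\otimes\k((t))$. The initial ideal is prime, contains no monomials, and is invariant under a subtorus of dimension $n+1$. So it defines an affine semigroup algebra. This algebra is the reduction of the $\k[[t]]$-algebra $\hat\A$ spanned by the monomials in the generators. As at the end of the proof of Proposition \ref{prop-kh}, $\hat\A\cap A[t^{\pm1}]$ is a toric degeneration. Now apply Theorem \ref{th-main}.
\end{proof}

\section{Examples}\label{sec-ex}
The first two examples prove Corollary \ref{cor-rc}, and the third proves Corollary \ref{cor-inv}.

\begin{example}[Varieties with trivial Chow group]
Let $Y$ be smooth. By Theorem \ref{th-main}, every point of $Y$ is the center of a toric degeneration if and only if $\CH_0(Y)\otimes\Q=\Q$. This condition does not involve the polarization. It holds when $Y$ is rationally connected, and in particular when $Y$ is Fano (\cite[Chapter V]{Ko}).
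\end{example}

\begin{example}[Abelian varieties]
An ample line bundle on an abelian variety is a translate of a symmetric one. For symmetric $L$, the class $c_1(L)^n$ is a multiple of the class of the origin in $\CH_0\otimes\Q$ (\cite{Be}). So \eqref{eq-chow} holds for every polarization.
\end{example}

\begin{example}[Rings of invariants]
Let $A=\k[V]^G$ with $G$ finite or semisimple. The ring $A$ is normal. We may assume that $\dim A\geq2$, since otherwise $A$ is a polynomial ring. Let $W\subset\Spec(A)$ be the union of the vertex and the cone over $\Sing Y$. It has codimension at least $2$.

The preimage of $W$ in $V$ contains no divisor. Otherwise it would contain a $G$-stable divisor. Since $G$ has only finitely many characters, this divisor would be the zero set of an invariant, and it would map onto a divisor in $\Spec(A)$.

So a general line in $\P(V)$ maps into $Y_\reg$. Hence a general point $p\in Y$ is joined to each point of a general zero-dimensional linear section by a complete rational curve in $Y_\reg$. Theorem \ref{th-normal} now applies.
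\end{example}

\begin{example}[Products]
Let $(Y_1,L_1)$ and $(Y_2,L_2)$ be smooth polarized varieties. The top power of $c_1(L_1\boxtimes L_2)$ is a multiple of the exterior product of the top powers of the $c_1(L_i)$. So \eqref{eq-chow} holds at $(p_1,p_2)$ if and only if it holds at both $p_1$ and $p_2$, as one sees by pushing forward to the factors. Thus the product has a toric degeneration if and only if both factors do.
\end{example}

\end{document}
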